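\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}{Question}
\newtheorem*{THMA}{Theorem A}
\newtheorem*{THMB}{Theorem B}
\newtheorem*{THMAP}{Theorem A'}
\newtheorem*{THMC}{Theorem C}
\newtheorem*{GGW}{Gan--Guo--Wang Theorem}

\begin{document}
\title[Poisson statistics for the quantum harmonic chain]{Poisson level spacing statistics for the quantum harmonic chain: diatomic case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Berry--Tabor Conjecture, Harmonic Chain, Energy Level Statistics, Restricted Projections}

\begin{abstract}
We consider a chain of $n$ quantum particles with alternating masses, joined by identical springs, and its energy levels in a window of fixed width at an energy proportional to $n$. For almost every mass ratio, and at every positive temperature, we prove that the normalized levels converge to a Poisson process as $n\to\infty$. Consecutive spacings are therefore asymptotically independent and exponentially distributed, and their ratios have density $(1+r)^{-2}$. Thus a harmonic oscillator, the standard exception to the Berry--Tabor Conjecture, obeys the conjecture in the thermodynamic limit. The Hamiltonian has no disorder and depends on one parameter, which is held fixed.

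The main mathematical ingredient is a theorem on tangencies in exponentially large families of analytic functions, in which the order of contact may grow with the size of the family.
\end{abstract}
\maketitle

\section{Introduction}
The energy levels of an integrable quantum system are expected to look locally like independent random numbers. Harmonic oscillators with a fixed number of degrees of freedom are known to violate this rule. The oscillators of solid state physics, however, have very many degrees of freedom, and their frequencies are determined by very few parameters. We prove that the rule holds for the textbook example, the diatomic chain.

Mathematically, the problem concerns the values of a linear form in a growing number of variables, whose coefficients move along a curve. We describe the results first as statements about the chain and then from this second point of view.

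\subsection{Physical Perspective}
Berry and Tabor \cite{BT} conjectured that the levels of a generic integrable system, normalized to have mean spacing one, follow a Poisson law. They also observed that harmonic oscillators do not. Bleher \cite{B} proved that with two degrees of freedom the distribution of spacings typically has no limit. When the ratios of frequencies form a basis of a number field, it oscillates quasiperiodically in $\log E$, by work of Bleher, Homma, Ji, Roeder and Shen \cite{BHJRS} and of Haynes and Roeder \cite{HR}. Marklof \cite{M1} obtained limit laws for the correlation functions by averaging over all of the frequencies. He showed that these laws approach those of independent random variables if the dimension is afterwards sent to infinity.

For other integrable systems with finitely many parameters, the rigorous results mainly concern the pair correlation \cite{Sa,EMM,M2,KMW,Lu}. Sinai \cite{Si} and Major \cite{Ma} proved Poisson laws for a model defined by a rough random curve. For many-body systems, Poisson statistics are the usual numerical signature of integrability \cite{PZB,CMM}, and the harmonic chain serves as the heuristic example in \cite{DKPR}. The proofs known to us in the many-body setting use independent random couplings whose number grows with the system \cite{BCMN,BK,DH}.

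Let $n=2N-1$. The diatomic chain with fixed ends $x_0=x_{n+1}=0$ has Hamiltonian
\[
H=-\sum_{i=1}^n\frac1{2M_i}\frac{\partial^2}{\partial x_i^2}+\frac12\sum_{i=0}^n(x_{i+1}-x_i)^2,
\]
where $M_i=M_1$ for odd $i$, $M_i=M_2$ for even $i$, and $M_1>M_2$. We choose units in which $M_1^{-1}+M_2^{-1}=2$, and we record the mass ratio by
\[
b=\frac{2\sqrt{M_1M_2}}{M_1+M_2}\in(0,1).
\]
Put $\theta_j=\pi j/2N$. The frequencies solve $(2-M_1\omega^2)(2-M_2\omega^2)=4\cos^2\theta_j$, and they are
\begin{equation}\label{freq}
\omega_j(b)=\sqrt{1+b\sin\theta_j}\mp\sqrt{1-b\sin\theta_j}\qquad(1\le j\le n).
\end{equation}
The sign is minus for $j\le N$ (acoustic modes) and plus for $j>N$ (optical modes). Measured from the ground state, the energy levels are
\[
e(m)=e_b(m)=m_1\omega_1(b)+\dots+m_n\omega_n(b),\qquad m\in\ZZ_{\ge0}^n .
\]

Given $E>0$, let $\mu(m)=Z^{-1}\exp(-\beta e(m))$ be the Gibbs probability measure with mean energy $E$. Let $\sigma^2$ be the variance of the energy, and set
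\[
S=\beta E+\log Z,\qquad \rho(x)=\frac{\exp(S+\beta(x-E))}{\sqrt{2\pi}\,\sigma}.
\]
By a \emph{thermodynamic limit} we mean that $n\to\infty$ while $E/n$ stays in a compact subset of $(0,\infty)$. Then $\beta$ also stays in such a set, and the entropy $S$ is of order $n$. Fix $\Delta E>0$ and list the levels in the window, with multiplicity, as
\[
E\le e_1\le\dots\le e_\ell<E+\Delta E .
\]
The spacings are $\delta_i=e_{i+1}-e_i$, and the normalized spacings are $\overline\delta_i=\rho(e_i)\delta_i$.

\begin{THMA}
For almost every $b\in(0,1)$ the following hold in every thermodynamic limit and for every $\Delta E>0$.
\begin{itemize}
\item[(1)] {\bf Mean Density:} $\ell\sim\int_E^{E+\Delta E}\rho(x)\,dx$.
\item[(2)] {\bf Poisson Law:} For all $l\ge1$ and $s_1,\dots,s_l\ge0$,
\[
\frac1\ell\#\big\{i:\overline\delta_i>s_1,\ \dots,\ \overline\delta_{i+l-1}>s_l\big\}\longrightarrow e^{-(s_1+\dots+s_l)} .
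\]
\end{itemize}
\end{THMA}

The ratio statistic of Oganesyan and Huse \cite{OH} needs no normalization.

\begin{THMB}
For almost every $b\in(0,1)$, in every thermodynamic limit and for all $\Delta E>0$ and $r>0$,
\[
\frac1\ell\#\{i:\delta_i\le r\,\delta_{i-1}\}\longrightarrow\frac r{1+r}.
\]
\end{THMB}

\begin{remark}
The mean spacing is exponentially small in $n$, and these theorems involve no averaging over $b$ or over the temperature. They fail for a dense set of $b$; see Section \ref{sec.example}. Our proof does not produce an explicit $b$ for which they hold.
\end{remark}

\subsection{Mathematical Perspective}
If $\Delta E=\omega_n$, then the levels in the window correspond to the fractional parts of a linear form in $n-1$ variables, evaluated at the lattice points of a simplex. This is the setting of the higher dimensional Steinhaus problem of \cite{BHJRS,HR}, except that the dimension now grows. Theorems A and B will follow from:

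\begin{THMAP}
For almost every $b\in(0,1)$, in every thermodynamic limit, the following holds. If $x$ is chosen uniformly from an interval $[E+s_1,E+s_2]$, with $0\le s_1<s_2$ fixed, then the point process
\[
\xi_x=\{\rho(x)(e(m)-x):m\in\ZZ_{\ge0}^n\}
\]
converges in distribution to the Poisson process of intensity one.
\end{THMAP}

The proof has two ideas. The first is that the levels near $E$ form a translated subset of the levels near a higher energy, because one can add phonons to any state. If we add phonons at random to modes of low frequency, then this subset is a random thinning. Information about \emph{pairs} of nearby levels is enough to show that the thinning is almost independent, and hence that all correlations are Poissonian. This is modeled on the classical relation between thinning and Cox processes \cite{Me}; compare also \cite{RA}.

To study pairs we let $b$ vary. Transversal crossings of the curves $b\mapsto e_b(m)$ are easy to count, and the difficulty lies in the tangencies. The results of \cite{KM,GGW,Z} control tangencies of bounded order. In our problem the pigeonhole principle produces near contacts whose order is a power of $n$. The second idea is that if such contacts were too common, then the curves would have too many distinct sums.

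Let $C_0,\Sigma\ge1$ and $k=\Sigma^{0.55}$. Let $\mc F$ be a finite set of functions that are holomorphic near $\{|z|\le10\}$ and real on the real axis, and let $\mc G=\mc F-\mc F$. We call $\mc F$ \emph{$\Sigma$-admissible} if
\begin{itemize}
\item[(i)] $\#\mc F\le e^\Sigma$;
\item[(ii)] every nonzero $g\in\mc G$ satisfies $\max_{|z|\le10}|g|\le e^k$ and $\max_{[0,1]}|g|\ge e^{-k}$;
\item[(iii)] for every $p\ge1$, at most $(2p)^{C_0\Sigma}$ functions are sums of $p$ elements of $\mc G$.
\end{itemize}

\begin{THMC}
Let $\Sigma$ be large in terms of $C_0$, and let $\mc F$ be $\Sigma$-admissible. There are subsets $\mc F_h\subset\mc F$, depending measurably on $h\in[0,1]$, such that
\[
\int_0^1\#(\mc F\setminus\mc F_h)\,dh\le \exp(-\Sigma^{0.1})\,\#\mc F
\]
and no two distinct $f_1,f_2\in\mc F_h$ satisfy both
\[
|f_1(h)-f_2(h)|\le e^{-0.95\Sigma}\qquad\text{and}\qquad|f_1'(h)-f_2'(h)|\le e^{-\Sigma/5}.
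\]
\end{THMC}

What matters is that $0.95<1$. The theorem excludes tangencies at distances much larger than the mean spacing of $e^\Sigma$ values.

\begin{question}
Suppose that the masses are equal and $n+1$ is an odd prime, so that $\omega_j=2\sin(\pi j/(2n+2))$. This is an algebraic case in the sense of \cite{HR}. Does the conclusion of Theorem A hold?
\end{question}

\subsection{Plan for the paper}
Section \ref{sec.prelim} collects the results that we quote. We prove Theorem C in Section \ref{sec.C} and Theorem A' in Section \ref{sec.A}. The latter uses only the statement of Theorem C. Theorems A and B are deduced in Section \ref{sec.gaps}, and Section \ref{sec.example} exhibits exceptional mass ratios.

\section{Notation and preliminary results}\label{sec.prelim}
We write $|K|$ for Lebesgue measure and $\|x\|$ for the distance from $x\in\RR$ to the nearest integer. The letters $c,C$ denote positive constants, and $X\lesssim Y$ means $X\le CY$.

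We use three classical facts \cite{BE} about polynomials of degree $d$ on an interval $K$.
\begin{itemize}
\item Markov's inequality: $\max_K|P'|\le2d^2|K|^{-1}\max_K|P|$.
\item Remez's inequality: $|\{x\in K:|P(x)|\le\varepsilon\max_K|P|\}|\le4\varepsilon^{1/d}|K|$.
\item The Chebyshev polynomial of $K$ is bounded by $1$ on $K$. Its modulus increases away from $K$, and is at least $\frac12e^{d\sqrt\tau}$ at distance $\tau|K|$ from $K$, for $\tau\le1$.
\end{itemize}
We also use Bronshtein's theorem \cite{Br}. For $B\le JL$, the concave $J$-Lipschitz functions on $[0,L]$ that vanish at $0$ can be split into $\exp(C\sqrt{JL/B})$ classes of diameter at most $B$ in the uniform norm.

Fix $D\ge2$. Let $\mc V$ be the space of real polynomials of degree at most $D$, with the Euclidean norm of $(g(0),\dots,g^{(D)}(0))$. Put $\pi^1_hg=g(h)$ and $\pi^2_hg=(g(h),g'(h))$, and let $\kappa\in\{1,2\}$. For each $h$ in a $\delta$-net of $[-1,1]$, tile $\mc V$ by boxes with $\kappa$ sides of length $\delta$ and the other sides of length $1$, parallel to $\ker\pi_h^\kappa$. The following is the case of the moment curve in \cite[Theorem 2.1]{GGW}.

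\begin{GGW}
Let $0<\alpha<\kappa$ and $\gamma>0$. Let $\nu$ be a nonzero measure on the unit ball with $\nu(B(x,r))\le C_\nu r^\alpha$ for all $x,r$. If a collection $\mathbb W$ of the boxes covers each point of the support of $\nu$ at least $c\delta^{\gamma-1}$ times, then
$\#\mathbb W\gtrsim\nu(\mc V)C_\nu^{-1}\delta^{-1-\alpha+C\sqrt\gamma}$. Here $C$ depends only on $D$, and the implied constant depends only on $D,\alpha,\gamma,c$.
\end{GGW}

We need a standard reformulation. Proportions of $X\times[0,1]$ refer to the product of counting measure and Lebesgue measure.

\begin{lemma}\label{proj}
For each $\varepsilon>0$ there is $\gamma>0$ such that the following holds for small $\delta$. Let $X$ be a finite subset of the unit ball of $\mc V$ with $\#(X\cap B(x,r))\le A(r/\delta)^\kappa$ for all $x$ and all $r\ge\delta$. Then
\[
\#\{x'\in X:|\pi_h^\kappa(x-x')|\le\delta\}\le A\delta^{-\varepsilon}
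\]
for all but a proportion $\delta^\gamma$ of the pairs $(x,h)\in X\times[0,1]$.
\end{lemma}

\begin{proof}
Otherwise there are at least $\frac12\delta^\gamma\#X$ points $x$ for which the bound fails on a set of $h$ of measure at least $\frac12\delta^\gamma$. Spread a unit mass over the $\delta$-ball around each of them. The resulting measure $\nu$ has $C_\nu\lesssim A\delta^{-\kappa}$ for every $\alpha<\kappa$. Let $\mathbb W$ consist of the boxes that meet its support and whose projection lies within $C\delta$ of the projections of more than $A\delta^{-\varepsilon}$ points of $X$. Then $\#\mathbb W\lesssim\delta^{\varepsilon-1}\#X/A$, and the support is covered $\gtrsim\delta^{\gamma-1}$ times. The theorem gives $\delta^\varepsilon\gtrsim\delta^{\gamma+\kappa-\alpha+C\sqrt\gamma}$, which is false when $\gamma$ and $\kappa-\alpha$ are small.
\end{proof}

\section{Proof of Theorem C (Absence of Tangencies)}\label{sec.C}
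In Sections \ref{ss.prof}--\ref{ss.small} we show that, on most intervals of length $e^{-\lambda\Sigma}$, the family $\mc F$ is a well separated set of polynomials of bounded degree. Section \ref{ss.poly} treats such sets.

\subsection{Profiles}\label{ss.prof}
For nonzero $g\in\mc G$ and $a\in[0,1]$, write $g(z)=\sum c_i(z-a)^i$ and define the \emph{profile}
\[
\Psi_{g,a}(s)=\min_i\,(is-\log|c_i|),\qquad s\ge0 .
\]
It is concave and piecewise linear. Its right derivative $j_{g,a}(s)$ is the smallest minimizing index, and measures the order to which $g$ vanishes at $a$ on the scale $e^{-s}$. By (ii) we have $|c_i|\le e^k9^{-i}$ and $\sum|c_i|\ge e^{-k}$. It follows that $|\Psi_{g,a}(0)|\le4k$ and $j_{g,a}(0)\le3k$.

\begin{proposition}\label{order}
There is $\lambda=\lambda(C_0)>0$ such that, for all $a$ outside a set of measure at most $\Sigma\exp(-\Sigma^{0.2})$, every nonzero $g\in\mc G$ satisfies $\Psi_{g,a}(\lambda\Sigma)\le\Sigma/200$.
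\end{proposition}

Let $J_0=J_0(C_0)$ be a large power of two, and put $L_J=\Sigma J^{-1.1}$. We will prove the following claim for each power of two $J\in[J_0,3k]$.

\smallskip\noindent
{\bf Claim.} The set $A$ of those $a$ for which some nonzero $g\in\mc G$ has $j_{g,a}(L_J)\ge J$ and $j_{g,a}(L_{2J})<2J$ has measure at most $\exp(-\Sigma^{0.2})$.
\smallskip

Outside these sets, descending induction gives $j_{g,a}(L_J)<J$ for all $g$ and all powers of two $J\ge J_0$. Hence $\Psi_{g,a}(L_{J_0})\le4k+C\sum_{J\ge J_0}JL_J\le\Sigma/200$, and the proposition follows with $\lambda=J_0^{-1.1}$.

Suppose that the claim fails, and write $L=L_J\gtrsim\Sigma^{0.395}$. For each $a\in A$ choose a function $g_a$ as in the claim, with coefficients $c_i(a)$ and profile $\Psi_a$. On $[L/2,L]$ the slopes of $\Psi_a$ lie in $[J,2J)$, and $|\Psi_a|\le\Sigma^2$. Let $B\ge1$ be a parameter. By Bronshtein's theorem we may shrink $A$ so that
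\begin{equation}\label{class}
|\Psi_a-\Psi_{a'}|\le B\ \text{ on }[L/2,L]\quad(a,a'\in A),\qquad |A|\ge e^{-H},\quad H=C\sqrt{JL/B}+2\Sigma^{0.2}.
\end{equation}
Let $\Psi$ be one of these profiles. We will contradict (iii) by finding many distinct sums of the $g_a$.

To tell sums apart we use the classical apolar pairing. For a polynomial $P$ of degree $d$, put
\begin{equation}\label{apolar}
W_G=\sum_{i=0}^d(-1)^iG^{(i)}P^{(d-i)},\qquad\text{so that}\qquad W_G'=(-1)^dG^{(d+1)}P .
\end{equation}

\subsection{Contacts of large order}
The next lemma separates a function with a cluster of about $j$ zeros at $0$ from all functions with such a cluster slightly to the left.

\begin{lemma}\label{isolate}
Let $\Lambda=\Sigma^{10}$. Let $B,j,Q$ be positive integers with $Q\ge2$, $j+2B\le\Sigma/2$ and $j\ge20B\sqrt Q\log\Sigma$. There is a linear functional $\mc L$ with the following properties, for every $G(z)=\sum\gamma_i(z-a)^i$ with $|\gamma_i|\le\Lambda^{B-|i-j|}$.
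\begin{itemize}
\item[(1)] If $-1\le a\le-1/Q$, then $|\mc LG|\le2\Sigma^{-5}$.
\item[(2)] If $a=0$, $|\gamma_j|=1$, and $|\gamma_i|\le\Lambda^{i-j}$ for $i<j$, then $|\mc LG|\ge\frac12$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $U$ be the multiple of the Chebyshev polynomial of degree $j$ of $[-1,-1/Q]$ with $U(0)=1$. Put $r=2B$, $d=j+r$, $P=z^rU$ and $\mc LG=W_G(0)/j!$. We have $|U|\le1$ on $[-1,0]$ and $|U|\le2\Sigma^{-20B}$ on $[-1,-1/Q]$. By Markov's inequality, each derivative of $U$ or $P$ costs at most a factor $\Sigma^2$ on either interval.

In case (1),
\[
|W_G(a)|\le2\Sigma^{-20B}\sum_{i\le d}i!\,\Lambda^{B-|i-j|}\Sigma^{2(d-i)}\le6\,j!\,\Sigma^{-6B}.
\]
On $[a,0]$ we have $|G^{(d+1)}|\le(d+1)!\,\Lambda^{B-r-1}(1-1/\Lambda)^{-d-2}\le j!\,\Sigma^{-5}$. Now integrate \eqref{apolar} from $a$ to $0$.

In case (2), the terms of $W_G(0)$ with $i>j$ vanish. The term with $i=j-t$ has modulus
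\[
(j-t)!\,|\gamma_{j-t}|\,\frac{(r+t)!}{t!}\,|U^{(t)}(0)|.
\]
This equals $j!\,r!$ for $t=0$, and is at most $j!\,r!\,(\Sigma^3/\Lambda)^t$ for $t\ge1$.
\end{proof}

\begin{proof}[Proof of the claim when $J\ge\Sigma^{0.1}$]
Take $Q=\lceil J^{1.15}\rceil$, $B=\lceil J^{0.41}\rceil$, $w=\log\Lambda$ and $T=\lfloor L/\log Q\rfloor$. Lemma \ref{isolate} applies to every $j\in[J,2J)$. Since $J\le3k$, we have $J/B\lesssim\Sigma^{-0.07}L$, and so $H=o(T)$.

Consider the tree of $Q$-adic intervals of generation at most $T$ that meet $A$. It has at least $e^{-H}Q^T$ leaves. Hence it has a branch $I_0\supset\dots\supset I_T$ along which the product of the numbers of children is at least $e^{-H}Q^T$. All but $2H$ of the $I_t$ with $t<T$ then have at least $Q/2$ children. Call $t$ \emph{good} if $I_t$ has at least $Q/2$ children and if $s=t\log Q$ satisfies
\begin{equation}\label{second}
[s-w,s+3w]\subset[L/2,L],\qquad|\Psi(s-w)-2\Psi(s+w)+\Psi(s+3w)|\le B .
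\end{equation}
The slope of $\Psi$ decreases by less than $J$ on $[L/2,L]$, so the last inequality excludes only $O(wJ/B)=o(T)$ values of $t$. Thus at least $T/3$ values are good.

Go through the good $t$ in decreasing order. For each, choose a side of $I_{t+1}$ containing at least half of the other children of $I_t$. Moving outward from $I_{t+1}$, pick a point of $A$ in the second, fourth, sixth, \dots\ of these children. This gives a sequence of at least $TQ/30\ge2\Sigma^{1.004}$ points, of which we keep the first $p=\lceil\Sigma^{1.004}\rceil$. If $y$ is picked at stage $t$, then all earlier points lie on one side of $y$, at distances between $e^{-s}/Q$ and $e^{-s}$.

For such a $y$, let $j$ be the right derivative of $\Psi_y$ at $s+w$, and let $M=|c_j(y)|e^{-js}$. By the definition of $j$,
\[
|c_i(y)|e^{-is}\le M\Lambda^{i-j}\qquad\text{for all }i.
\]
Concavity, \eqref{class} and \eqref{second} give $\Psi_y(s-w)\ge\Psi_y(s+w)-2wj-3B$. Comparing $\Psi_a$ with $\Psi_y$ at $s\pm w$, we obtain
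\[
|c_i(a)|e^{-is}\le e^{4B}M\Lambda^{-|i-j|}\qquad\text{for all }a\in A\text{ and all }i.
\]
So Lemma \ref{isolate} applies to the functions $M^{-1}g_a(y\pm e^{-s}z)$, with the appropriate sign. It shows that $g_y$ is not a combination of its predecessors with coefficients in $\{0,\pm1\}$. The $2^p$ subset sums of our $p$ functions are therefore distinct. By (iii), $2^p\le(2p)^{C_0\Sigma}$, which is false.
\end{proof}

\subsection{Contacts of small order}\label{ss.small}
Here we use fewer summands, with many choices for each.

\begin{proof}[Proof of the claim when $J_0\le J<\Sigma^{0.1}$]
Take $B=1$, $Q=\lceil\exp(L/(1000J^2))\rceil$, $q=\log Q$ and $w=10Jq$. Then $H\lesssim\sqrt\Sigma$, while $q\gtrsim\Sigma^{0.69}$. Choose nested $Q$-adic intervals $I_t$, of length $e^{-tq}$, in each of which $A$ has density at least $e^{-H}$.

The profile $\Psi$ has fewer than $J$ corners in $[L/2,L]$. We can therefore select $J^2$ values of $t$ for which $\Psi$ is linear on $[tq-w,tq+w]\subset[L/2,L]$. Consider one of them, and let $j\in[J,2J)$ be the slope. Rescale $I_t$ to $[0,1]$, and multiply the functions by $e^{\Psi(tq)}$. By \eqref{class} at $tq$ and $tq\pm w$, each $g_a$ with $a\in A\cap I_t$ becomes a function
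\begin{equation}\label{pure}
G_a(z)=\gamma_a(z-a)^j+O(C^Je^{-w})\quad(|z|\le1),\qquad e^{-1}\le|\gamma_a|\le e .
\end{equation}

Let $R=\lfloor J/10\rfloor$. Cut the rescaled $I_t$ into $2R+4$ intervals containing equal amounts of $A$. Each amount, and hence each length, is at least $e^{-q/20}$, so $I_{t+1}$ meets at most two of them. Choose $R$ of the intervals, no two adjacent, and none equal or adjacent to one that meets $I_{t+1}$. In each chosen interval fix an $e^{-Jq/4}$-separated set of at least $e^{Jq/5}$ points of $A$.

Now pick one point $a$ from each of these $J^2R$ sets, and form the sum of the $g_a$. We show that different choices give different sums. Suppose not, and let $t$ be the smallest stage at which two choices with the same sum differ. Let $y$ be a point of that stage that is used in only one choice. Let $Y$ be the set of all other points of that stage used in either choice, so that $\#Y<2R$. In the rescaled variable, fix $x\in I_{t+1}$ and put
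\[
P(z)=(z-x)^{j-\#Y}\prod_{a\in Y}(z-a),\qquad \mc LG=(-1)^jW_G(0)/j!\,.
\]
By \eqref{apolar}, $\mc L$ sends $(z-a)^j$ to $P(a)$. By Cauchy's estimates, $|\mc LG|\le C^J\max_{|z|\le1}|G|$. Moreover
\[
|P(y)|\ge e^{-0.35Jq},\qquad P=0\ \text{ on }Y,\qquad|P|\le e^{-0.8Jq}\ \text{ on }I_{t+1}.
\]
Apply $\mc L$ to the difference of the two sums. The stages before $t$ cancel, and the points of later stages lie in $I_{t+1}$. By \eqref{pure}, the term of $y$ exceeds the total of the at most $J^3$ other terms. This is a contradiction.

We have found $\exp(J^3Rq/5)\ge\exp(cJ^{0.9}\Sigma)$ distinct sums of at most $J^3$ elements of $\mc G$. By (iii), $J^{0.9}\lesssim C_0\log J$, which is false if $J_0$ is large enough. This completes the proof of Proposition \ref{order}.
\end{proof}

\subsection{Polynomials of bounded degree}\label{ss.poly}
For $g\in\mc V$ put $\Phi_g=e^{1.84\Sigma}g^2+e^{0.2\Sigma}(g')^2$. In this subsection constants depend on $D$, and a subset of $X\times[0,1]$ is \emph{small} if its proportion is at most $e^{-c\Sigma}$.

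\begin{lemma}\label{poly}
Let $X$ be an $e^{-\Sigma/100}$-separated subset of the unit ball of $\mc V$, with $\#X\le e^\Sigma$. After deleting a small set from $X\times[0,1]$, any two remaining pairs $(x,h)\ne(x',h)$ satisfy $\Phi_{x-x'}(h)>e^{-0.04\Sigma}$.
\end{lemma}

\begin{proof}
Let $\varepsilon=1/(200D)$.

{\it Step 1.} By separation, a ball of radius $r$ contains at most $\max(1,4e^{1.02\Sigma}r^2)$ points of $X$. For each integer $s\in[0.1\Sigma,0.51\Sigma]$, apply Lemma \ref{proj} with $\kappa=2$, $\delta=e^{-s}$ and $A=4e^{1.02\Sigma-2s}$. The union of the exceptional sets is small.

Cut $[0,1]$ into intervals $K$ of length comparable to $e^{-0.1\Sigma}$. In each, choose $h_K$ at which the number of exceptional $x$ is at most its average over $K$. Let $X_K$ be the set of the other $x$, and delete $(X\setminus X_K)\times K$. For $s$ in the above range, $\pi^2_{h_K}$ sends $O(e^{(1.02+\varepsilon)\Sigma-2s})$ points of $X_K$ into any square of side $e^{-s}$.

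Let $\|g\|_K$ be the norm of $g$ after rescaling $K$ to $[0,1]$. A ball of radius $e^{-s}$ in this norm projects into a rectangle with sides $O(e^{-s})$ and $O(e^{0.1\Sigma-s})$. Cover the rectangle by squares of side $\max(e^{-s},e^{-0.51\Sigma})$. We find that the ball contains
\begin{equation}\label{KT}
O\big(e^{(0.92+\varepsilon)\Sigma-s}\big)\ \text{ points of }X_K,\qquad\text{for }0.2\Sigma\le s\le0.92\Sigma .
\end{equation}

{\it Step 2.} If $h\in K$ and $\Phi_g(h)\le1$, then $|g(h)|\le e^{-0.92\Sigma}$ and $\|g\|_K\le Ce^{-0.2\Sigma}$. Cover $X_K$ by boundedly overlapping $\|\cdot\|_K$-balls of radius $O(e^{-0.2\Sigma})$, such that every ball of radius $Ce^{-0.2\Sigma}$ about a point of $X_K$ lies in one of them. Dilate each to the unit ball. By \eqref{KT}, Lemma \ref{proj} applies with $\kappa=1$, $\delta\asymp e^{-0.72\Sigma}$ and $A=O(e^{\varepsilon\Sigma})$. Delete its exceptional pairs, and call the pairs that are left \emph{good}. For each good $(x,h)$ there are $O(e^{2\varepsilon\Sigma})$ good $(x',h)$ with $\Phi_{x-x'}(h)\le1$.

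{\it Step 3.} Call $(x,h)$ \emph{very good} if $x$ is good on at least two thirds of every subinterval of $[0,1]$ containing $h$. By the maximal inequality, the other pairs form a small set. Let $x\neq x'$, and let $K'$ be a component of $\{\Phi_{x-x'}<1\}$ in $[0,1]$. By separation $K'\ne[0,1]$, so $\sup_{K'}\Phi_{x-x'}=1$. By Remez's inequality, the part of $K'$ where $\Phi_{x-x'}\le e^{-0.04\Sigma}$ has measure at most $4e^{-4\varepsilon\Sigma}|K'|$. If $x$ and $x'$ are both very good at some point of $K'$, then both are good on a third of $K'$.

Fix $x$, sum over $K'$ and $x'$, and use Step 2. The set of $h$ at which $x$ is very good, and $\Phi_{x-x'}(h)\le e^{-0.04\Sigma}$ for some very good $x'\ne x$, has measure $O(e^{-2\varepsilon\Sigma})$. We delete these pairs, and those that are not very good.
\end{proof}

\begin{proof}[Proof of Theorem C]
Take $\lambda$ from Proposition \ref{order} and $D=\lceil3/\lambda\rceil$. Cut $[0,1]$ into intervals of length between $\frac12e^{-\lambda\Sigma}$ and $e^{-\lambda\Sigma}$. Put $\mc F_h=\emptyset$ on the intervals contained in the exceptional set of the proposition. In any other interval choose a point $a$ outside that set, and rescale the interval to $[0,1]$.

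Fix $f_0\in\mc F$ and replace each $f-f_0$ by its Taylor polynomial of degree $D$ at $a$. The error is $O(e^{-2\Sigma})$ in $C^1$. After multiplication by $ce^{-k}$ these polynomials lie in the unit ball, and by Proposition \ref{order} they are $e^{-\Sigma/100}$-separated. The two inequalities in Theorem C would give $\Phi\le4e^{-0.06\Sigma}+4e^{-0.2\Sigma}$ for the corresponding difference. Lemma \ref{poly} completes the proof.
\end{proof}

\section{Proof of Theorem A' (Poisson Law)}\label{sec.A}
Fix a compact range of $\beta$ in $(0,\infty)$. Fix a closed interval $I\subset(0,1)$, so short that the affine map from $[0,1]$ onto $I$ sends $\{|z|\le10\}$ into $\{|b|<1\}$. We use this map when applying Theorem C. Countably many such choices cover all cases, and constants may depend on them. A quantity is \emph{negligible} if it is $O(\exp(-n^c))$ for some $c>0$.

For $b\in I$ we have
\[
\omega_j\asymp j/n,\qquad\omega_j\le2,\qquad|\omega_j'|+|\omega_j''|\lesssim j/n,\qquad S\asymp\sigma^2\asymp n .
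\]
Under $\mu$ the $m_j$ are independent, and $\mu(m_j\ge t)=e^{-\beta\omega_jt}$ for integers $t\ge0$.

\subsection{Two properties of the frequencies}
For $v\in\ZZ^n$ we can write
\[
e_b(v)=\sum_{i\bmod4N}u_i\sqrt{1+b\sin\theta_i},
\]
where $u_i=u_{2N-i}$, $u_0=0$, $u_{\pm N}=\pm v_N$, and $u_{\pm j}=\frac12(v_{2N-j}\pm v_j)$ for $1\le j<N$. The map $v\mapsto u$ is injective. The following use of Chebyshev polynomials is in the spirit of \cite{BEK}.

\begin{lemma}\label{sep}
Let $v\ne0$ and $2\le2q\le L\le N$. If the support of $u$ is $q$-separated and misses $L$ consecutive residues, then
\[
\max_{b\in I}|e_b(v)|\ge\exp\big(-CN(Lq)^{-1/2}\log(2\|v\|_1)\big).
\]
\end{lemma}

\begin{proof}
Let $i_0$ be the first point of the support after the gap. Put $\alpha=\pi L/8N$, $\alpha'=\alpha+\pi q/2N$ and $\theta_*=\theta_{i_0}-\alpha$. Every other $\theta_i$ in the support is at distance at least $\alpha'$ from $\theta_*$. Let $T(\theta)$ be the Chebyshev polynomial of degree $d$ of $[-1,\cos\alpha']$, evaluated at $\cos(\theta-\theta_*)$. Since $\cos\alpha-\cos\alpha'\gtrsim Lq/N^2$, the choice $d=\lceil CN(Lq)^{-1/2}\log(2\|v\|_1)\rceil$ gives $|\sum u_iT(\theta_i)|\ge1$.

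By the symmetry of $u$, we may replace $T(\theta)$ by $\frac12(T(\theta)+T(\pi-\theta))$. This is a polynomial in $\sin\theta$ of degree at most $d$, with coefficients at most $C^d$. The coefficient of $b^t$ in $e_b(v)$ is $\binom{1/2}{t}\sum u_i\sin^t\theta_i$. Cauchy's estimates therefore give $\max_{|b|\le1/2}|e_b(v)|\ge C^{-d}$. Since $|e_b(v)|\le3\|v\|_1\le e^d$ for $|b|<1$, the two-constants theorem gives the result.
\end{proof}

Put $|v|_*=\sum(j/n)|v_j|$ and fix a large $C_1$. Call $m$ \emph{regular} if $|m|_*\le C_1n$ and if $\max_{b\in I}|e_b(m-m')|\ge\exp(-n^{0.54})$ for every other $m'\in\ZZ_{\geq 0}^n$ with $|m'|_*\le C_1n$.

\begin{lemma}\label{regular}
The irregular $m$ have negligible Gibbs measure.
\end{lemma}

\begin{proof}
By Chernoff's bound, $|m|_*>C_1n$ has negligible probability. Let $\mc X$ be the set of nonzero $v$ with $\|v\|_1\le n^3$ and $\max_I|e_b(v)|<\exp(-n^{0.54})$. It remains to bound the probability that $m+v\ge0$ for some $v\in\mc X$.

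Choose $\asymp n^{0.06}$ disjoint blocks of $L=\lceil n^{0.94}\rceil$ consecutive integers in $[N/2,N)$, and adjoin to each its image under $j\mapsto2N-j$. By Lemma \ref{sep} with $q=1$, an element of $\mc X\cup\{0\}$ is determined by its restriction to any one block. Let $R(v)$ be the sum of $|v_j|$ over all the blocks. Then $R(v)\gtrsim n^{0.06}$ on $\mc X$. Some block contributes $O(R(v)n^{-0.06})$, so at most $n\exp(CRn^{-0.06}\log n)$ elements of $\mc X$ have $R(v)=R$. Since $|e_b(v)|\le1$,
\[
\mu(m+v\ge0)=\exp\Big(-\beta\sum_{v_j<0}\omega_j|v_j|\Big)\lesssim e^{-cR(v)} .
\]
Summing over $\mc X$ proves the lemma.
\end{proof}

The second property controls the level density down to the scale $\delta_0=\exp(-n^{0.01})$.

\begin{lemma}\label{weyl}
If $b\in I$ and $1\le2\pi\tau\le2/\delta_0$, then $\sum_j\|\tau\omega_j\|^2\ge\sqrt n$.
\end{lemma}

\begin{proof}
Let $\Omega(\theta)=\sqrt{1+b\sin\theta}-\sqrt{1-b\sin\theta}$. As $i$ runs over the residues modulo $4N$, the nonzero values of $|\Omega(\theta_i)|$ are the acoustic frequencies, each taken at most four times.

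Put $r=\lceil n^{0.02}\rceil$ and $D=r^3$. For subsets of $\{1,\dots,D\}$, the power sums of orders $0,\dots,r-1$ take at most $D^{r^2}<2^D$ joint values. So there are $\epsilon_l\in\{0,\pm1\}$, not all zero, with $\sum_{l=1}^D\epsilon_ll^t=0$ for $0\le t<r$. Let
\[
G(x,y)=\tau\sum_{l=1}^D\epsilon_l\,\Omega(x+ly).
\]
By Taylor expansion, $|G|\lesssim\tau De^{-r}=o(1)$ for $0\le y\le c/D$. The first Fourier coefficient of $\Omega$ is nonzero, and $G$ has the Fourier coefficients $\tau\epsilon_l\widehat\Omega(1)$. Hence $\max|G|\ge c_1$ for some constant $c_1\in(0,\frac14)$. Let $y_*\ge c/D$ be the least positive $y$ with $\max_x|G(x,y)|=c_1$.

The function $G$ is holomorphic and bounded by $e^r$ within distance $c/D$ of $\RR^2$. On horizontal or vertical segments of length $c'/D$, it is thus approximated to within $O(1)$ in $C^1$ by Taylor polynomials of degree $O(r)$. Markov's inequality gives $|\nabla G|\lesssim Dr^2$ on $\RR\times[0,y_*]$. Consequently $c_1/2\le|G|\le c_1$ on a square of side $\gtrsim r^{-5}$. For a proportion $\gtrsim r^{-10}$ of the pairs $(i,i')$ modulo $4N$, we then have
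\[
c_1^2/4\le\|G(\theta_i,\theta_{i'})\|^2\le D\sum_{l=1}^D\|\tau\Omega(\theta_{i+li'})\|^2 .
\]
Averaging gives $\sum_j\|\tau\omega_j\|^2\gtrsim nr^{-16}\asymp n^{0.68}$.
\end{proof}

Fix a Schwartz function $\phi$ with $\widehat\phi=1$ on $[-1,1]$ and $\widehat\phi=0$ outside $[-2,2]$, and put $\phi_\delta=\delta^{-1}\phi(\cdot/\delta)$. Let $\nu$ be the law of $e(m)$ under $\mu$. The formula for the characteristic function of a geometric variable gives
\[
|\widehat\nu(t)|\le\exp\Big(-c\sum_j\|t\omega_j/2\pi\|^2\Big).
\]
This is at most $e^{-cnt^2}$ for $|t|\le1$, and at most $e^{-c\sqrt n}$ for $1\le|t|\le2/\delta_0$. The variables $\omega_jm_j$ have bounded third moments. The usual proof of the local limit theorem now gives, for every $b\in I$,
\begin{equation}\label{llt}
\nu*\phi_{\delta_0}(y)\sim\frac1{\sqrt{2\pi}\,\sigma},\qquad\#\{m:y\le e(m)<y+s\}\sim\int_y^{y+s}\rho ,
\end{equation}
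for each fixed $s>0$, uniformly for $|y-E|\le\log^2n$.

\subsection{Concentration of levels and their velocities}
In order to integrate over $b$ we need measures that do not depend on $b$. Take a grid of $O(n^4)$ pairs $(\beta_0,b_0)$ with mesh $n^{-2}$. Let $\mu_0$ and $S_0$ be the Gibbs measure and the entropy at a grid point. If this is the grid point nearest to $(\beta,b)$, then
\begin{equation}\label{compare}
S=S_0+O(1/n),\qquad\mu(m)=(1+O(1/n))\,\mu_0(m)\quad\text{for }|m|_*\lesssim n .
\end{equation}
Let $\mc A(\Sigma)$ be the set of regular $m$ with $\mu_0(m)\le e^{-\Sigma}$. A prime denotes differentiation in $b$. For regular $m$ we have $|e_b''(m)|\lesssim n$.

\begin{proposition}\label{box}
Let $n^{0.01}\le\Sigma\lesssim n$. There are sets $\mc M_b(\Sigma)\subset\mc A(\Sigma)$ such that $\int_I\mu_0(\mc A(\Sigma)\setminus\mc M_b(\Sigma))\,db$ is negligible, uniformly in $\Sigma$, and
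\[
\mu_0\{m\in\mc M_b(\Sigma):(e_b(m),e_b'(m))\in\mc R\}\le4e^{-\Sigma}
\]
for every $b\in I$ and every rectangle $\mc R$ of size $e^{-0.95\Sigma}\times e^{-\Sigma/5}$ parallel to the axes.
\end{proposition}

\begin{proof}
We decompose $\mu_0$ into uniform measures on admissible families. Let $c_0$ be a small constant.

First let $\Sigma\ge c_0n$. The energies of any set of at most $e^\Sigma$ regular $m$ form a $\Sigma$-admissible family, with $C_0$ independent of $n$. Indeed, (ii) follows from regularity, and (iii) follows from
\[
\#\{v:|v|_*\le2C_1pn\}\le e^{2C_1n}\prod_j\sum_{t\in\ZZ}e^{-j|t|/np}\le(Cp)^n .
\]
Let $a=\mu_0(\mc A(\Sigma))$ and $F=\lfloor ae^\Sigma\rfloor$. We may assume that $F\ge1$. A probability measure on a finite set with atoms at most $1/F$ is a mixture of uniform measures on sets of size $F$. So the restriction of $\mu_0$ to $\mc A(\Sigma)$ is such a mixture, with total weight $a$, and $a/F\le2e^{-\Sigma}$.

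Now let $\Sigma<c_0n$ and $r=\lfloor\Sigma/\log2\rfloor$. Choose $Cr$ indices in $[N/4,N/2]$ that are $q$-separated, with $q\asymp N/r$. For such an index, the last binary digit of $m_j$ is independent of the other digits. It can be generated as a fair coin with a probability bounded below, and as $0$ otherwise. Except with probability $e^{-cr}$, at least $r$ fair coins are used. Condition on everything except the values of the first $r$ coins. Up to negligible mass, this writes $\mu_0$ as a mixture of uniform measures on cubes with $2^r$ vertices. By Lemma \ref{sep}, with $L\asymp N$, the energies of distinct vertices differ by at least $\exp(-C\sqrt r\log r)$ somewhere on $I$. The cubes are therefore $\Sigma$-admissible.

In either case, apply Theorem C to each component of the mixture and discard the exceptional elements. We obtain measures $\lambda_b\le\mu_0$ whose deficit on $\mc A(\Sigma)$ is negligible on average over $b$. Each component keeps at most one element in $\mc R$, so $\lambda_b$ gives $\mc R$ mass at most $2e^{-\Sigma}$. Take $\mc M_b(\Sigma)=\{m\in\mc A(\Sigma):\lambda_b(m)\ge\frac12\mu_0(m)\}$.
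\end{proof}

\subsection{A law of large numbers at a higher energy}
Put $E'=E+22\beta^{-1}\log n$, so that $\rho(E')=n^{22}\rho(E)$. For a smooth, compactly supported $\varphi$ with $0\le\varphi\le1$, write
\[
\varphi_m(y)=\varphi\big(\rho(E)(e(m)-y)\big).
\]

\begin{proposition}\label{lln}
For almost every $b\in I$, for all such $\varphi$ and all $\Delta E>0$, uniformly in $\beta$,
\[
\int_{E'}^{E'+\Delta E}\Big|n^{-22}\sum_m\varphi_m(y)-e^{\beta(y-E')}\int\varphi\Big|\,dy\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
Fix a grid point and let $\Sigma_*=S_0+21\log n$. Let $\nu_b^*$ be the image under $e_b$ of the restriction of $\mu_0$ to $\mc A(\Sigma_*)$. Let $\delta_*\asymp e^{-S_0}/n$ be of the form $2^{-i}\delta_0$. We first show that
\begin{equation}\label{L1}
\int_I\|\nu_b^**(\phi_{\delta_*}-\phi_{\delta_0})\|_1\,db\lesssim n^{-8}.
\end{equation}
The argument is a version of velocity averaging \cite{GLPS}.

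Let $\delta=2^{-i}\delta_0\ge\delta_*$ with $i\ge1$, and put
\[
\psi=\phi_\delta-\phi_{2\delta},\qquad\Sigma=\min\big(\Sigma_*,\,0.97^{-1}\log(1/\delta)\big),\qquad\tau=\delta e^{\Sigma/5}.
\]
Then $\delta\le e^{-0.97\Sigma}$ and $e^{-\Sigma}/\delta\lesssim n^{-20}$. Cut $I$ into intervals $K$ of length comparable to $\tau$. Choose $b_K\in K$ at which $\mu_0(\mc A(\Sigma)\setminus\mc M_b(\Sigma))$ is at most its average over $K$. For $b\in K$, discard all $m\notin\mc M_{b_K}(\Sigma)$, and replace $e_b(m)$ by its linearization at $b_K$. Call the resulting measure $\widetilde\nu_b$. Since $n\tau^2/\delta\le ne^{-\Sigma/2}$, the integral $\int_I\|(\nu_b^*-\widetilde\nu_b)*\psi\|_1\,db$ is negligible.

Let $\lambda$ be the planar measure with mass $\mu_0(m)$ at $(e_{b_K}(m),e'_{b_K}(m))$ for each remaining $m$. The Fourier transform of $\widetilde\nu_b$ is $\widehat\lambda(t,t(b-b_K))$, and $\widehat\psi$ is supported where $|t|\asymp1/\delta$. Plancherel's theorem, used in one and then in two dimensions, gives
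\[
\int_K\|\widetilde\nu_b*\psi\|_2^2\,db\lesssim\delta\iint_{|t|\lesssim1/\delta,\ |u|\lesssim\tau/\delta}|\widehat\lambda(t,u)|^2\,dt\,du\lesssim\frac\tau\delta\,\sup_{\mc R}\lambda(\mc R)\lesssim\frac{\tau e^{-\Sigma}}\delta .
\]
Here $\mc R$ ranges over rectangles of size $\delta\times\delta/\tau$, and the last step is Proposition \ref{box}. The measure $\widetilde\nu_b$ is supported in an interval of length $O(n)$. By Cauchy--Schwarz, $\int_I\|\nu_b^**\psi\|_1\,db\lesssim n^{-9.5}$. Summing over the $O(n)$ values of $\delta$ proves \eqref{L1}.

By the Borel--Cantelli lemma, for almost every $b$ and all large $n$, the integrand in \eqref{L1} is at most $1/n$ for all $O(n^4)$ grid points. Use the grid point nearest to $(\beta,b)$. By \eqref{compare} and Lemma \ref{regular}, $\nu_b^*$ and $\nu$ differ by $O(1/n)$ in total variation on $[E'-2,\infty)$. Since $1/n=o(1/\sigma)$, it follows from \eqref{llt} that $\sqrt{2\pi}\,\sigma\,\nu*\phi_{\delta_*}\to1$ in $L^1[E'-1,E'+\Delta E+1]$.

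Finally, convolve with $\chi(y)=\rho(E)\varphi(-\rho(E)y)$. We have $\|\chi-\chi*\phi_{\delta_*}\|_1\lesssim\delta_*\rho(E)=o(1/\sigma)$, and
\[
\sqrt{2\pi}\,\sigma\,\nu*\chi(y)=(1+o(1))\,\frac{\rho(E)}{\rho(y)}\sum_m\varphi_m(y).
\]
The proposition follows.
\end{proof}

\subsection{Nearby levels have few vacancies in common}
Call the mode $j$ \emph{soft} if $n^{0.9}\le j\le2n^{0.9}$. Let $V(m)$ be the set of soft $j$ with $m_j=0$, and put $\overline V=\beta\sum_{j\text{ soft}}\omega_j\asymp n^{0.8}$. A soft mode is vacant with probability $\beta\omega_j+O(n^{-0.2})$. By Hoeffding's inequality,
\begin{equation}\label{V1}
|\#V(m)-\overline V|\le n^{0.75}
\end{equation}
outside a set of negligible $\mu$-measure. Call a pair $(m,m')$ \emph{correlated} if $\#(V(m)\cap V(m'))\ge n^{0.75}$. Under $\mu_0\otimes\mu_0$ this cardinality is a sum of independent indicators with mean $O(n^{0.7})$. So the correlated pairs have measure at most $\exp(-n^{0.75})$.

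\begin{proposition}\label{pairs}
For almost every $b\in I$, uniformly in $\beta$, one can delete a set of negligible $\mu$-measure so that the following holds. No two distinct remaining $m,m'$ with energies in $[E,E'+\log n]$ are correlated and satisfy $|e(m)-e(m')|\le \frac12ne^{-S}$.
\end{proposition}

\begin{proof}
Fix a grid point and let $\delta=ne^{-S_0}$. Let $\mc N$ be the set of regular $m$ with $|\log\mu_0(m)+S_0|\le\log^2n$. We will delete from $\mc N$ a set that depends on $b$ and has negligible $\mu_0$-measure on average over $I$, so that no correlated pair at distance at most $\delta$ remains. The Borel--Cantelli lemma, Lemma \ref{regular} and \eqref{compare} then give the proposition. For distinct $m,m'\in\mc N$ write $g(b)=e_b(m-m')$. We classify the pairs with $|g(b)|\le\delta$ by the size of $g'(b)$.

{\it Very slow crossings.} Apply Theorem C to $\mc N$ with $\Sigma=1.01S_0$. The masses of the elements of $\mc N$ agree up to a factor $\exp(2\log^2n)$, so the deleted mass is negligible on average. The remaining pairs have $|g'(b)|>e^{-0.202S_0}$.

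{\it Slow crossings.} Let $\eta\in[e^{-0.21S_0},e^{-\sqrt n}]$ be a power of two, and let $\Sigma=4\log(1/\eta)$. Then $\mc N\subset\mc A(\Sigma)$ and $\delta\le\eta^4$. Cut $I$ into intervals $K$ of length comparable to $\eta^{2.9}$. Choose $b_K$ as in the last proof, and for $b\in K$ delete all $m\notin\mc M_{b_K}(\Sigma)$. Suppose that a remaining pair satisfies
\begin{equation}\label{slow}
|g(b)|\le\delta,\qquad\eta\le|g'(b)|\le2\eta
\end{equation}
for some $b\in K$. Since $|g''|\lesssim n$, we have $\eta/2\le|g'|\le3\eta$ throughout $K$. So \eqref{slow} holds on a subset of $K$ of measure $O(\delta/\eta)$, and $|g(b_K)|\lesssim\eta^{3.9}$. By Proposition \ref{box}, whose rectangles have size $\eta^{3.8}\times\eta^{0.8}$, such pairs have total mass $O(\eta^4)$. Hence the mass of the pairs satisfying \eqref{slow}, integrated over $I$, is
\[
O\big(\eta^{-2.9}\cdot\eta^4\cdot\delta/\eta\big)=O(\delta\eta^{0.1}).
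\]

{\it Transversal crossings.} For any pair, the set where $|g|\le\delta$ and $|g'|\ge e^{-\sqrt n}$ has measure $O(n\delta e^{2\sqrt n})$. To see this, cut $I$ into intervals of length $ce^{-\sqrt n}/n$. The integrated mass of the \emph{correlated} pairs of this kind is thus $O(n\delta\exp(2\sqrt n-n^{0.75}))$.

In the last two cases the integrated mass is $\delta$ times a negligible quantity, also after summing over $\eta$. Each $m'\in\mc N$ has mass at least $\delta\exp(-2\log^2n)$. We can therefore delete every $m$ that belongs to one of these pairs, at a negligible average cost.
\end{proof}

\subsection{Thinning}
Let $b$ satisfy Propositions \ref{lln} and \ref{pairs}. Put $\Pi(x)=\prod_m(1-\varphi_m(x))$. We will show that, for every $\Delta E>0$,
\begin{equation}\label{laplace}
\int_E^{E+\Delta E}\Pi(x)\,dx=\int_0^{\Delta E}\exp\Big(-e^{\beta s}\int\varphi\Big)ds+o(1).
\end{equation}

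Let $z\in\{0,1\}^n$ be a random vector supported on the soft modes. Its soft coordinates are independent, and each equals $1$ with probability $p=22\log n/\overline V$. Then $e(z)$ has mean $E'-E$ and variance $O(n^{-0.1}\log n)$. The map $m\mapsto m+z$ is a bijection from $\ZZ_{\ge0}^n$ onto $\{m\ge z\}$, so
\[
\Pi(y-e(z))=\prod_{m\ge z}(1-\varphi_m(y)).
\]
Since $0\le\Pi\le1$, we obtain
\begin{equation}\label{thin}
\int_E^{E+\Delta E}\Pi(x)\,dx=\int_{E'}^{E'+\Delta E}\EE\prod_{m\ge z}(1-\varphi_m(y))\,dy+o(1).
\end{equation}

Each level within distance $1$ of the latter window has mass $\gtrsim n^{-22}e^{-S}$, and $\varphi_m$ is supported in an interval of length $O(\sqrt n\,e^{-S})$. Hence, for $y$ outside a set of measure $o(1)$, the following hold:
\begin{itemize}
\item every $m$ with $\varphi_m(y)\ne0$ satisfies \eqref{V1};
\item no two such $m$ are correlated;
\item $n^{-22}\sum_m\varphi_m(y)=t+o(1)$, where $t=e^{\beta(y-E')}\int\varphi$.
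\end{itemize}
Fix such a $y$ and an integer $l\ge1$. For distinct $m^1,\dots,m^l$ with $\varphi_{m^i}(y)\neq0$, the union of the sets $V(m^i)$ has $l\overline V+O_l(n^{0.75})$ elements. We have $m\ge z$ exactly when $z$ vanishes on $V(m)$. Therefore
\[
\mathbb P(m^1,\dots,m^l\ge z)=(1-p)^{l\overline V+O_l(n^{0.75})}=(1+o(1))\,n^{-22l}.
\]
It follows that the $l$-th elementary symmetric function of the numbers $\varphi_m(y)$, $m\ge z$, has expectation $t^l/l!+o(1)$. By the Bonferroni inequalities, the integrand on the right of \eqref{thin} is $e^{-t}+o(1)$. This proves \eqref{laplace}.

By subtraction, \eqref{laplace} also holds for every fixed subinterval of the window. Pass to a subsequence along which $\beta$ converges, and let $x=E+s$ be uniformly distributed. Convergence of Laplace functionals shows that $s$ and $\{\rho(E)(e(m)-x)\}$ converge jointly, and that given $s$ the limit is a Poisson process of intensity $e^{\beta s}$. Multiplying the points by $e^{\beta s}=\rho(x)/\rho(E)$ gives Theorem A'. \qed

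\section{Spacings and Proof of Theorems A and B}\label{sec.gaps}
Part (1) of Theorem A is contained in \eqref{llt}, and holds for every $b$.

For Part (2), choose $x$ in the window with density proportional to $\rho$. Theorem A', applied to subintervals, shows that $\xi_x$ still converges to the Poisson process. Let $\chi\ge0$ be continuous and compactly supported, with integral one. Let $G$ be a continuous, compactly supported function of $l$ variables, and consider
\[
Y=\sum_{y\in\xi_x}\chi(y)\,G(\text{the $l$ gaps of $\xi_x$ that follow }y).
\]
Integrating over $x$ and using \eqref{llt} gives
\[
\EE Y=\frac1\ell\sum_iG(\overline\delta_i,\dots,\overline\delta_{i+l-1})+o(1).
\]
The nonnegative variables $\sum_{y\in\xi_x}\chi(y)$ converge in distribution, and by \eqref{llt} their means converge to the mean of the limit. They are thus uniformly integrable, and so are the variables $Y$. Hence $\EE Y$ converges to its value for the Poisson process, which is the expectation of $G$ at $l$ independent exponential variables of mean one. This proves Theorem A.

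Theorem B follows from the case $l=2$, since the ratio of two independent exponential variables is at most $r$ with probability $r/(1+r)$. \qed

\section{Worked example: a resonant mass ratio}\label{sec.example}
Suppose that $3$ divides $N$. The modes $j_-=N/3$ and $j_+=5N/3$ both have $\sin\theta_j=\frac12$. By \eqref{freq}, their frequencies satisfy
\[
\omega_-^2+\omega_+^2=4,\qquad\omega_-\omega_+=b .
\]
Take $b=16/17$, which corresponds to $M_1/M_2\approx2.02$. Then $\omega_-=2/\sqrt{17}$ and $\omega_+=8/\sqrt{17}$, so one optical phonon can be exchanged for four acoustic phonons without changing the energy. Every eigenvalue therefore has an eigenstate with $m_{j_+}=0$, and the number of zero spacings in the window is at least the number of states in it with $m_{j_+}\ge1$. Removing one optical phonon identifies these states with all the states in the window shifted down by $\omega_+$. By \eqref{llt}, a proportion at least $\exp(-8\beta/\sqrt{17})+o(1)$ of the spacings vanish.

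The same argument applies whenever $\omega_+/\omega_-$ is rational, that is, when $b=4\kappa/(1+\kappa^2)$ for a rational $\kappa>2+\sqrt3$. These values are dense in $(0,1)$. The words ``almost every'' in Theorems A and B thus cannot be replaced by ``every'' on any interval of mass ratios.

\end{document}
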